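\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\He}{\mathcal{H}}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\numberwithin{equation}{section}

\title{Hecke algebras are spanned by straight segments}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Losev proved that the Hecke algebra of a complex reflection group $W$ has a largest
finite dimensional quotient, of dimension $|W|$. We give an elementary proof, which
also shows that this quotient is the whole algebra. In fact, we obtain the
Brou\'e--Malle--Rouquier freeness theorem over $\mathbb{Z}[{\bf u}^{\pm1}]$ with no
use of the classification. The main tools are parallel transport along straight
segments and the triangle inequality.
\end{abstract}
\maketitle

\section{Introduction}
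Let $\h$ be a finite dimensional Hermitian space and $W\subset U(\h)$ a finite group
generated by complex reflections. We write $\mathfrak H$ for the set of its reflection
hyperplanes and $\h^{reg}$ for the complement of their union. By Steinberg's theorem,
$\h^{reg}$ is the locus where $W$ acts freely. Fix $x_0\in\h^{reg}$. The braid group
is $B_W:=\pi_1(\h^{reg}/W)$, based at the image of $x_0$.

For $\Gamma\in\mathfrak H$, the elements of $W$ fixing $\Gamma$ pointwise form a cyclic
group $W_\Gamma$, of order $\ell_\Gamma$, say. It is generated by the rotation $s_\Gamma$
about $\Gamma$ through the angle $2\pi/\ell_\Gamma$. Take a ball centered on $\Gamma$ that
meets no other reflection hyperplane, and a point $x\notin\Gamma$ of this ball. Rotating $x$
about $\Gamma$ through the angles from $0$ to $2\pi/\ell_\Gamma$, we get an
\emph{elementary arc} from $x$ to $s_\Gamma x$. It projects to a loop in $\h^{reg}/W$ whose
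free homotopy class depends only on $\Gamma$. Let $T_\Gamma\in B_W$ represent this class.

Let $R:=\mathbb Z[{\bf u}^{\pm1}]$ be the ring of Laurent polynomials in variables
$u_{\Gamma,j}$, $0\leqslant j<\ell_\Gamma$, where $u_{w\Gamma,j}=u_{\Gamma,j}$ for $w\in W$.
Brou\'e, Malle and Rouquier \cite{BMR} define the Hecke algebra $\He_{\bf u}(W)$ by imposing
on the group algebra $RB_W$ the relations
\begin{equation}\label{eq:Hecke}
\prod_{j=0}^{\ell_\Gamma-1}(T_\Gamma-u_{\Gamma,j})=0,\qquad \Gamma\in\mathfrak H.
\end{equation}
Any ring homomorphism $q:R\to\C$ gives a specialization
$\He_q(W):=\C\otimes_R\He_{\bf u}(W)$. Losev's theorem \cite[Theorem 1.1]{L} says that
$\He_q(W)$ has a smallest two-sided ideal $I$ of finite codimension, and that this
codimension is $|W|$. We prove it in the following stronger form.

\begin{Thm}\label{Thm:main}
The $R$-module $\He_{\bf u}(W)$ is free of rank $|W|$. In particular, for every $q$, the
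ideal $I=0$ is the smallest two-sided ideal of finite codimension in $\He_q(W)$, and
$\dim\He_q(W)/I=|W|$.
\end{Thm}

Losev shows that the KZ functor of \cite{GGOR}, defined on the category $\mathcal O$ of a
rational Cherednik algebra, is essentially surjective; see \cite{Th} for the setting of
varieties with a finite group action. His argument uses the Riemann--Hilbert correspondence,
the Bezrukavnikov--Etingof isomorphisms and local cohomology. The first claim of Theorem
\ref{Thm:main} was conjectured in \cite{BMR} and is known through the classification.
In characteristic zero, Etingof \cite{E} derived it from Losev's theorem and case-by-case
results. Over $R$ it is due to Ariki, Koike, Brou\'e, Malle, Marin, Pfeiffer, Chavli and
Tsuchioka, and rests partly on computer calculations. We refer to \cite[2.2]{CCPP} for the
history; that paper also verifies all exceptional groups by a single computer procedure.
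We do not know of an earlier proof of freeness that avoids the classification.\footnote{A
uniform construction of bases is alluded to in \cite{Cha}. We have seen only excerpts of that
preprint, in which freeness is quoted from the case-by-case literature.}

Here is the idea of our proof. View the regular module as a local system on $\h^{reg}$, and
transport $1$ from each point of the orbit $Wx_0$ to a variable point $y$ along a straight
segment. This gives $|W|$ vectors in the fiber at $y$. A vector jumps when its segment sweeps
across a reflection hyperplane. We will see that, up to a unit factor, it changes only by a
combination of the vectors coming from \emph{strictly shorter} segments. So the span of the
$|W|$ vectors never jumps, and this forces it to be the whole fiber.

That $|W|$ spanning elements are linearly independent is an old observation from \cite{BMR};
we include its short proof. Our contribution is the spanning argument, which has several
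relatives. Allcock and Basak \cite{AB} use straight paths, and reflections that decrease
distances, to find generators of braid-like groups. Honda, Krutowski, Tian and Yuan
\cite{HKTY} obtain Hecke algebras from Morse theory on path spaces. Our ordering of the
vectors by distance imitates a Stokes filtration, and the way in which jumps propagate is
reminiscent of the spectral networks of \cite{GMN}. No result of these three papers is used.

Section \ref{S_gen} fixes conventions on local systems and recalls the linear independence.
Section \ref{S_proof} contains the spanning argument.

\section{Generalities}\label{S_gen}
\subsection{The regular local system}\label{SS_loc}
We multiply loops so that parallel transport is a left action of the fundamental group.
(The other convention replaces $\He_{\bf u}(W)$ by its opposite, which does not affect the
theorem.) The left $RB_W$-module $\He_{\bf u}(W)$ then defines a locally constant sheaf of
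$R$-modules on $\h^{reg}/W$. No finiteness assumption is needed for this. Let $N$ be its
pull-back to $\h^{reg}$. It has the following properties.
\begin{itemize}
\item The fibers satisfy $N_{wx}=N_x$ for $w\in W$, and paths $\gamma$ and $w\gamma$ have the
same parallel transport.
\item The fiber at each point of the orbit $O:=Wx_0$ is $\He_{\bf u}(W)$.
\item Transport along an elementary arc from $x$ to $s_\Gamma x$ is an operator on $N_x$ that
satisfies the relation (\ref{eq:Hecke}) for $\Gamma$.
\end{itemize}
Over a ball or a segment in $\h^{reg}$ we identify all fibers of $N$ by transport. A
\emph{subsystem} of $N$ over an open set is a subsheaf given on each ball in that set by one
fixed $R$-submodule of the fiber. Thus, on an open set, an inclusion of one subsystem in
another, or the membership of a section in a subsystem, can be checked on a dense subset.

\subsection{Linear independence}
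The next lemma is the monodromy argument of \cite[proof of Theorem 4.24]{BMR}; see also
\cite[Proposition 2.4]{M}. For each $\Gamma$, choose a linear form $\alpha_\Gamma$ with kernel
$\Gamma$.

\begin{Lem}\label{Lem:indep}
For each $w\in W$, let $T_w\in B_W$ be the class of some path in $\h^{reg}$ from $wx_0$ to
$x_0$. Then the $T_w$ are $R$-linearly independent in $\He_{\bf u}(W)$.
\end{Lem}
\begin{proof}
Put $\zeta_\Gamma:=e^{2\pi i/\ell_\Gamma}$ and take small complex numbers
$k_{\Gamma,j}=k_{w\Gamma,j}$. Let $r_\Gamma\in\C W_\Gamma$ be the element acting by
$k_{\Gamma,j}$ where $s_\Gamma$ acts by $\zeta_\Gamma^{-j}$. Consider the $W$-equivariant system
$$df=\omega f,\qquad \omega:=\sum_{\Gamma} r_\Gamma\,d\log\alpha_\Gamma,$$
for a function $f$ with values in $\C W$.

To see that it is integrable, we check that $\omega\wedge\omega=0$. This form equals
$\sum_Z\omega_Z\wedge\omega_Z$, where $Z$ runs over the codimension $2$ intersections of
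reflection hyperplanes and $\omega_Z$ is the part of $\omega$ with $\Gamma\supset Z$. Fix
$\Gamma_0\supset Z$ and write $\omega_Z=r_Z\,d\log\alpha_{\Gamma_0}+\eta$, where
$r_Z:=\sum_{\Gamma\supset Z}r_\Gamma$. The form $\eta$ is pulled back from the curve
$\mathbb P(\h/Z)$, so $\eta\wedge\eta=0$. For $\Gamma\supset Z$, the group $W_\Gamma$ permutes
the hyperplanes containing $Z$, so $r_Z$ commutes with $r_\Gamma$. Hence
$\omega_Z\wedge\omega_Z=0$.

We get a monodromy representation $\rho_k$ of $B_W$ on $\C W$, continuous in $k$, with
$\rho_0(T_w)=w$. To find $\rho_k(T_\Gamma)$, restrict the system to a small disk orthogonal to
$\Gamma$ at a general point, with coordinate $t=\alpha_\Gamma$. The resulting equation has a
simple pole with residue $r_\Gamma$, and no two eigenvalues of $r_\Gamma$ differ by a nonzero
integer. So it has a unique fundamental solution $G(t)t^{r_\Gamma}$ with $G$ holomorphic and
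$G(0)=1$. Uniqueness and equivariance give $G(\zeta_\Gamma t)=s_\Gamma G(t)s_\Gamma^{-1}$.
Therefore $\rho_k(T_\Gamma)$ is conjugate to $s_\Gamma^{-1}e^{2\pi i r_\Gamma/\ell_\Gamma}$, and
$\rho_k$ factors through $\He_{q(k)}(W)$, where
$$q(k):u_{\Gamma,j}\mapsto e^{2\pi i(j+k_{\Gamma,j})/\ell_\Gamma}.$$

By continuity, the operators $\rho_k(T_w)$ are linearly independent for small $k$. So if
$\sum_w c_wT_w=0$ with $c_w\in R$, then each $c_w$ vanishes at $q(k)$ for all small $k$.
These points fill an open subset of the torus of parameters, whence $c_w=0$.
\end{proof}

\section{Proof of the main theorem}\label{S_proof}
\subsection{Scheme of the proof}
For $a\in O$, the set
$$U_a:=\{y\in\h\mid [a,y]\subset\h^{reg}\}$$
is open and star-shaped about $a$. So $N$ has a unique section $v_a$ over $U_a$ with
$v_a(a)=1$.

A \emph{wall} is a real hyperplane of the form $\Gamma+\mathbb Ra$, with
$\Gamma\in\mathfrak H$ and $a\in O$. Different pairs $(\Gamma,a)$ may give the same wall, but the
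wall determines $\Gamma$, which is the only complex hyperplane it contains. If $[a,y]$ meets
$\Gamma$, then $y\in\Gamma+\mathbb Ra$. Call a point \emph{generic} if it lies on no wall. The
generic points form a dense $W$-stable set, contained in every $U_a$.

We want to show that the span of the vectors $v_a(y)$, $a\in O$, does not change across the
walls. To argue by induction, we also consider the span of the vectors coming from the points
of $O$ nearest to $y$. For $A\subset O$, define the open set
$$P_A:=\{y\in\h^{reg}\mid |y-a|<|y-b|\text{ for all }a\in A,\ b\in O\setminus A\}.$$

\begin{Prop}\label{Prop:sub}
For every $A\subset O$, there is a subsystem $F_A$ of $N$ over $P_A$ whose fiber at each generic
point $y\in P_A$ is $\sum_{a\in A}Rv_a(y)$.
\end{Prop}

In Subsection \ref{SS_jump} we compute the jump of $v_a$ just behind a reflection hyperplane.
In Subsection \ref{SS_ind} we follow this jump along the segment and prove the proposition.
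The theorem is deduced from the case $A=O$ in Subsection \ref{SS_end}.

\subsection{The jump near a hyperplane}\label{SS_jump}
Let $y\in\h^{reg}$ lie on exactly one wall $\Pi$, and let $a\in O$ be such that $y\notin U_a$.
If $[a,y]$ meets $\Gamma\in\mathfrak H$, then $\Pi=\Gamma+\mathbb Ra$. So the segment meets exactly
one reflection hyperplane $\Gamma$, and it does so at a single interior point $p$. Write
$s:=s_\Gamma$, $\ell:=\ell_\Gamma$ and $\alpha:=\alpha_\Gamma/\alpha_\Gamma(a)$. Then $\Pi$ is given
by $\operatorname{Im}\alpha=0$, and $\alpha$ is negative on $(p,y]$.

Choose a convex open neighborhood $D$ of $[a,y]$ that meets no reflection hyperplane except
$\Gamma$. Both halves $D^\pm:=\{x\in D\mid\pm\operatorname{Im}\alpha(x)>0\}$ lie in $U_a$.
Continuing $v_a$ from $D^+$ and from $D^-$ to a point $z\in(p,y]$, we get two vectors
$v_a^\pm(z)\in N_z$. Each of them is constant along $(p,y]$ with respect to transport.

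\begin{Lem}\label{Lem:jump}
There is $c\in R^\times$ such that, for all $z\in(p,y]$ close enough to $p$, the sections
$v_{sa},\ldots,v_{s^{\ell-1}a}$ are defined at $z$ and
$$v_a^+(z)-c\,v_a^-(z)\in Rv_{sa}(z)+\cdots+Rv_{s^{\ell-1}a}(z).$$
\end{Lem}
\begin{proof}
Let $E\subset D$ be an open ball centered at $p$. It is $W_\Gamma$-stable. The set
$\Omega:=\bigcup_j s^jD$ is $W_\Gamma$-stable, is star-shaped about $p$, and meets no reflection
hyperplane except $\Gamma$. Homotheties centered at $p$ move any loop in $\Omega\setminus\Gamma$
into $E\setminus\Gamma$, and $\arg\alpha:E\setminus\Gamma\to S^1$ is a homotopy equivalence. So a
path in $\Omega\setminus\Gamma$ is determined up to homotopy by its endpoints and the increment of
$\arg\alpha$ along it.

Let $z\in(p,y]\cap E$. We define paths $\gamma_j$ from $s^{-j}a$ to $z$, for
$0\leqslant j\leqslant\ell$. The paths $\gamma_0$ and $\gamma_\ell$ go from $a$ to $z$ through
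$D^-$ and $D^+$, respectively. For $0<j<\ell$, the path $\gamma_j$ is the straight segment. It lies
in the convex set $s^{-j}D$. It misses $\Gamma$, because $\alpha$ maps it to the segment from
$e^{-2\pi ij/\ell}\neq1$ to a negative number. Thus all $\gamma_j$ lie in $\Omega\setminus\Gamma$,
and the increment of $\arg\alpha$ along $\gamma_j$ is
$$-\pi+2\pi j/\ell,\qquad 0\leqslant j\leqslant\ell.$$
Let $n_j\in N_z$ be the transport of $1$ along $\gamma_j$. Then
$$n_0=v_a^-(z),\qquad n_j=v_{s^{-j}a}(z)\quad(0<j<\ell),\qquad n_\ell=v_a^+(z).$$

Comparing increments, we see that $\gamma_{j+1}$ is homotopic to $s^{-1}\gamma_j$ followed by the
elementary arc from $s^{-1}z$ to $z$. So $n_j=T^jn_0$, where $T$ is the transport along this arc.
Now apply $\prod_j(T-u_{\Gamma,j})=0$ to $n_0$. This is a linear relation among
$n_0,\ldots,n_\ell$ in which $n_\ell$ has coefficient $1$ and $n_0$ has the invertible coefficient
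$(-1)^\ell\prod_ju_{\Gamma,j}$.
\end{proof}

\subsection{Induction on the number of nearer points}\label{SS_ind}
In the setting of Subsection \ref{SS_jump}, put
$$C(z):=\{b\in O\mid |z-b|<|z-a|\},\qquad z\in(p,y].$$
Directly from the definitions, $z\in P_{C(z)}$.

\begin{Lem}\label{Lem:near}
The set $C(z)$ contains $sa,\ldots,s^{\ell-1}a$, and it can only grow as $z$ moves towards $y$.
\end{Lem}
\begin{proof}
The points $a$ and $s^ja$ have the same orthogonal projection to $\Gamma$. Since $\alpha(z)<0$, we
have $|\alpha(z)-e^{2\pi ij/\ell}|<|\alpha(z)-1|$ for $0<j<\ell$. This gives the first claim. If
$b\in C(z)$ and $z'\in[z,y]$, then
\[|z'-b|\leqslant|z'-z|+|z-b|<|z'-z|+|z-a|=|z'-a|.\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:sub}]
We use induction on $|A|$, starting with $F_\varnothing=0$.

\emph{Step 1: reduction to one wall.} It is enough to show that, on each open ball in $P_A$, the
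submodule $\sum_{a\in A}Rv_a(x)$ is the same for all generic $x$. Indeed, the resulting subsystems
over the balls agree on overlaps, by density. Two generic points of a ball can be joined inside it
by a broken line that crosses the walls finitely many times and avoids their pairwise
intersections, which have real codimension $2$. Away from the walls the submodule does not change.

So let $y\in P_A$ lie on exactly one wall. For $b\in O$, let $v_b^\pm(y)\in N_y$ be the
continuations of $v_b$ from the two sides of this wall, and set $F^\pm:=\sum_{b\in A}Rv_b^\pm(y)$.
We need $F^+=F^-$. This will follow if, for each $a\in A$,
\begin{equation}\label{eq:goal}
v_a^+(y)-c\,v_a^-(y)\in F^+\cap F^-\quad\text{for some }c\in R^\times.
\end{equation}
If $y\in U_a$, then $v_a^+(y)=v_a^-(y)$ and we take $c=1$. Otherwise we are in the setting of
Subsection \ref{SS_jump}. Since (\ref{eq:goal}) is symmetric in the two sides, we may label them as
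we did there. Take $c$ from Lemma \ref{Lem:jump}, and consider the constant section
$\xi:=v_a^+-c\,v_a^-$ of $N$ along $(p,y]$.

\emph{Step 2: following the jump from $p$ to $y$.} By Lemma \ref{Lem:near}, the set $C(z)$ takes
successive values $C_1\subset\cdots\subset C_m=C(y)$. As it is defined by strict inequalities, it
equals $C_i$ on an interval of the form $(z_{i-1},z_i]$, where $z_0=p$ and $z_m=y$. This interval
lies in $P_{C_i}$. Since $y\in P_A$ and $a\in A$, we have
$$C_m\subset A\setminus\{a\}.$$
So all the subsystems $F_{C_i}$ exist by the inductive assumption.

We claim that $\xi$ lies in $F_{C_i}$ along $(z_{i-1},z_i]$, for every $i$. It suffices to check
this at one point of the interval. For $i=1$, take $z$ close to $p$. The points
$sa,\ldots,s^{\ell-1}a$ belong to $C_1$, so the sections $v_{sa},\ldots,v_{s^{\ell-1}a}$ lie in
$F_{C_1}$ at the generic points near $z$, and hence at $z$. By Lemma \ref{Lem:jump}, so does $\xi$.
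Suppose now that the claim holds for some $i<m$. As $P_{C_i}$ is open, $\xi$ stays in $F_{C_i}$
slightly beyond $z_i$. On $P_{C_i}\cap P_{C_{i+1}}$ we have $F_{C_i}\subset F_{C_{i+1}}$, because
this is so at the generic points. The claim for $i+1$ follows.

\emph{Step 3: conclusion.} We have shown that $\xi(y)$ lies in the fiber of $F_{C_m}$ at $y$. This
fiber can be computed at a nearby generic point on either side of the wall. So it is spanned by
the $v_b^+(y)$ with $b\in C_m$, and also by the $v_b^-(y)$ with $b\in C_m$. As $C_m\subset A$, it is
contained in $F^+\cap F^-$. This proves (\ref{eq:goal}).
\end{proof}

\subsection{The basis}\label{SS_end}
Take $A=O$ in Proposition \ref{Prop:sub}. Since $P_O=\h^{reg}$, the subsystem $F_O$ is defined
everywhere. We have $v_{wa}(wy)=v_a(y)$ for generic $y$, so $F_O$ is $W$-stable and descends to
$\h^{reg}/W$. Its fiber at $x_0$ is therefore an $RB_W$-submodule of $\He_{\bf u}(W)$, that is, a
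left ideal. The section $v_{x_0}$ lies in $F_O$ at the generic points, hence on all of $U_{x_0}$.
So this ideal contains $v_{x_0}(x_0)=1$. As $\h^{reg}$ is connected, $F_O=N$.

Now fix a generic point $y$. We have just seen that the vectors $v_{wx_0}(y)$, $w\in W$, span
$N_y$. Transporting them along $[y,x_0]$, we find that $\He_{\bf u}(W)$ is spanned over $R$ by the
classes $T_w\in B_W$ of the broken lines
$$wx_0\longrightarrow y\longrightarrow x_0,\qquad w\in W.$$
By Lemma \ref{Lem:indep}, these $|W|$ elements form an $R$-basis. Their images then form a
$\C$-basis of $\He_q(W)$ for every $q$. Theorem \ref{Thm:main} is proved.\qed

\end{document}
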